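\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\bigO}{\mathcal O}
\newcommand{\HH}{\mathbf H}
\newcommand{\uu}{\mathbf u}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Asymptotics of Hankel determinants in several variables with a convex potential and Fisher-Hartwig singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Fisher-Hartwig formula for Hankel determinants of weights on $\R^d$, in every dimension $d$. The weight is built from a smooth convex potential and has root-type and jump-type singularities along any number of disjoint hypersurfaces in the bulk. We identify all terms down to the order $n^{d-1}$, which is the constant term when $d=1$. The formula gives gap probabilities for thinned multivariate orthogonal polynomial ensembles, and the analogue for these ensembles of the moments of a characteristic polynomial. In place of a Riemann-Hilbert problem, the proof uses a family of extremal ellipses.
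\end{abstract}

\section{Introduction and main results}
Let $d\ge1$. This paper concerns the behaviour, as $n\to\infty$, of
\begin{equation}
D_n(\vec\alpha,\vec\beta,V,W)=\det\Big(\int_{\R^d}x^{j+k}w(x)\,dx\Big)_{|j|,|k|<n},
\end{equation}
where $j,k$ are multi-indices. The weight is
\begin{equation}
w=e^{-\nu V}e^{W}\omega,\qquad \nu=n+\tfrac{d-1}{2},\qquad
\omega=\prod_{j=1}^m e^{\gamma_j(s_j(x))},\qquad \gamma_j(s)=\alpha_j\log|s|-i\pi\beta_j\sgn s,
\end{equation}
with $\alpha_j>-1$ and $\beta_j\in i\R$. The potential $V$ is smooth, has positive definite Hessian and tends to $+\infty$ at infinity. The function $W$ is real, smooth and $\bigO(V)$ at infinity. The singularities lie on disjoint, compact, connected, smooth hypersurfaces $\Sigma_1,\dots,\Sigma_m$, which are points if $d=1$. The smooth function $s_j$ vanishes only on $\Sigma_j$, is a signed distance near $\Sigma_j$, and is locally constant outside a thin tube around $\Sigma_j$; these tubes are disjoint. Using other defining functions for the $\Sigma_j$, or $n$ in place of $\nu$, amounts to changing $W$.

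With $N_n=\binom{n+d-1}{d}$, Heine's formula reads
\begin{equation}\label{heine}
D_n=\frac1{N_n!}\int\det\big(x_i^{\,j}\big)^2_{i\le N_n,\,|j|<n}\;\prod_{i=1}^{N_n}w(x_i)\,dx_i .
\end{equation}
The normalised integrand is a determinantal point process on $\R^d$, the multivariate orthogonal polynomial ensemble. For $d=1$ it is the law of the eigenvalues of a unitary invariant random matrix. In the Gaussian case, the norms of the Hermite polynomials give
$D_n(\vec0,\vec0,2|x|^2,0)=\prod_{|j|<n}j!\,(4\nu)^{-|j|}(\pi/2\nu)^{d/2}$.

For $d=1$ the asymptotics of $D_n$ are well understood. Smooth weights were treated in \cite{Jo,EM}, root-type singularities in \cite{Kr,BWW}, and a jump in \cite{IK}; see \cite{DIK} for Toeplitz determinants and \cite{CMNN} for circular $\beta$-ensembles. Charlier \cite{Ch} obtained the formula for an analytic one-cut regular potential and any number of singularities of both types. Put
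\begin{equation}
\lambda_j=\frac{\alpha_j^2}4-\beta_j^2,\qquad
\mathcal G_j=\frac{G(1+\frac{\alpha_j}2+\beta_j)\,G(1+\frac{\alpha_j}2-\beta_j)}{G(1+\alpha_j)},
\end{equation}
where $G$ is the Barnes function. The simplest case of \cite[Theorem 1.1]{Ch} says that multiplying the weight $e^{-2nx^2}$ by $e^{\gamma_1(x)}$ increases $\log D_n$ by
\begin{equation}\label{charlier}
-n\alpha_1(\tfrac12+\log2)+\lambda_1\log n+\log\mathcal G_1+\big(\tfrac{\alpha_1^2}4-3\beta_1^2\big)\log2+o(1).
\end{equation}

For $d\ge2$ the Riemann-Hilbert method of \cite{Ch} is not available, and much less is known. Pluripotential theory gives the leading order $n^{d+1}$ \cite{BB}. A central limit theorem for smooth statistics, whose variance has order $n^{d-1}$, is proved in \cite{BH} for product weights on a cube. Related results exist for other families of projections. These include Szeg\H o theorems on Zoll manifolds \cite{GO}, Widom's logarithmic term for Wiener-Hopf operators with jumps \cite{So}, and the same term for the number variance of trapped fermions \cite{DL}. Constant terms for fermions in rotationally symmetric traps were computed in the physics literature \cite{SLMS}. Here we obtain the Fisher-Hartwig formula for $D_n$ in all dimensions.

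The answer is expressed through ellipses. For $a\in\C^d$ let
\begin{equation}
X_a(\theta)=b+ae^{i\theta}+\bar ae^{-i\theta},
\end{equation}
where $b\in\R^d$ minimises the mean of $V(X_a(\theta))$. Then $\nabla V(X_a(\theta))$ has mean zero. Let $J_a(\theta)$ be the sum of its Fourier modes of negative frequency, and set
\begin{equation}\label{defH}
\Phi(a)=\big(X_a(0),\Im J_a(0)\big)\in\R^{2d},\qquad
H(\Phi(a))=\frac1{4\pi}\int_0^{2\pi}X_a\cdot\nabla V(X_a)\,d\theta .
\end{equation}
For $d=1$, the equation $H=1$ and the choice of $b$ are the Mhaskar-Rakhmanov-Saff conditions \cite{ST}. We will see that $\Phi$ is a diffeomorphism from $\{H\circ\Phi\le2\}$ onto its image, and that the sets $B_x=\{p:H(x,p)<1\}$ are convex. Define the bulk, the density and a quadratic form by
\begin{equation}
\mathcal S=\{x:B_x\ne\emptyset\},\qquad \psi(x)=\frac{|B_x|}{(2\pi)^d},\qquad
Q(f)=\int\sum_{k\ge1}k\,|\hat f_k|^2\;\frac{\delta(H-1)\,dx\,dp}{(2\pi)^d}.
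\end{equation}
Here $\hat f_k$, at the point $\Phi(a)$, is the $k$-th Fourier coefficient of $f\circ X_a$.

For $x\in\Sigma_j$ and $p'$ tangent to $\Sigma_j$ at $x$, let $\ell(x,p')$ be the length of the chord $B_x\cap(p'+\R\nabla s_j(x))$. Let $\varpi_j$ be the measure $(2\pi)^{1-d}dx\,dp'$ on $\{\ell>0\}$, and $|\varpi_j|$ its mass. For $d=1$ it is a unit mass, and $\ell=2\pi\psi$.

Finally we regularise $g=W+\log\omega$. Fix an even $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Put
\begin{equation}\label{reg}
\gamma_{j,r}(s)=\gamma_j(s)-(\chi\gamma_j)(s/r),\qquad u_r=\sum_j\gamma_{j,r}(s_j),\qquad g_r=W+u_r .
\end{equation}
The function $\gamma_{j,r}(s)=\alpha_j\log r+\gamma_{j,1}(s/r)$ is smooth. It is constant for $|s|\le r/2$ and equals $\gamma_j$ for $|s|\ge r$. With $\hat f(\xi)=\int fe^{-i\xi s}ds$ and Euler's constant $\gamma_E$, set
\begin{equation}
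\mathfrak m_j(\xi)=\frac{|\widehat{\gamma_{j,1}'}(\xi)|^2}{4\pi^2},\qquad
\mathfrak c_j=\int_0^\infty\mathfrak m_j'(\xi)\log\xi\,d\xi-\lambda_j\gamma_E .
\end{equation}
The function $\mathfrak m_j$ is smooth on $[0,\infty)$ and decays rapidly, and $\mathfrak m_j(0+)=\lambda_j$.

\begin{theorem}\label{main}
Let $d\ge1$, $\alpha_j>-1$, $\beta_j\in i\R$ and $\Sigma_j\subset\mathcal S$ for $j=1,\dots,m$. As $n\to\infty$,
\begin{equation}
\log\frac{D_n(\vec\alpha,\vec\beta,V,W)}{D_n(\vec0,\vec0,V,0)}=C_2\,\nu^d+C_3\,\nu^{d-1}\log\nu+C_4\,\nu^{d-1}+o(\nu^{d-1}),
\end{equation}
where
\begin{align}
&C_2=\int g\,\psi\,dx,\qquad C_3=\sum_{j=1}^m\lambda_j|\varpi_j|,\\
&C_4=\sum_{j=1}^m\int\big(\lambda_j\log\ell+\log\mathcal G_j\big)\,d\varpi_j
+\lim_{r\to0}\Big(\frac12Q(g_r)+\sum_{j=1}^m|\varpi_j|(\lambda_j\log r+\mathfrak c_j)\Big).\label{C4}
\end{align}
The limit exists and does not depend on $\chi$.
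\end{theorem}

The denominator has a complete expansion.

\begin{theorem}\label{free}
There are constants $F_k=F_k(V)$ such that, in the sense of asymptotic series,
\begin{equation}
\log\frac{D_n(\vec0,\vec0,V,0)}{D_n(\vec0,\vec0,2|x|^2,0)}\sim\sum_{k\ge0}F_k\,\nu^{d+1-2k},\qquad
F_0=-\int_0^1\!\!\int(V-2|x|^2)\,\psi_t\,dx\,dt .
\end{equation}
Here $\psi_t$ is the density associated with $V_t=(1-t)2|x|^2+tV$.
\end{theorem}

\begin{remark}\rm
By \eqref{heine}, Theorem \ref{main} gives the asymptotics of $\mathbb E\prod_i|f(x_i)|^\alpha$ for a polynomial $f$ that vanishes simply along a hypersurface in the bulk, and nowhere else. For $d=1$ and $f=x-t$ this is a moment of the characteristic polynomial. The theorem also applies to thinning. Let $\Sigma_1$ bound a domain $\Omega$, and delete each point in $\Omega$ independently with probability $\tau\in(0,1]$. Taking $\alpha_1=0$ and $\beta_1=\frac{i\log\tau}{2\pi}$ gives, down to the order $\nu^{d-1}$, the logarithm of the probability that no point remains in $\Omega$. Its first two terms are
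\[
\nu^d\log\tau\int_\Omega\psi\,dx+\frac{\log^2\tau}{4\pi^2}\,|\varpi_1|\,\nu^{d-1}\log\nu .
\]
For $V=2|x|^2$ one has $H=|x|^2+|p|^2/4$, so $B_x$ is the ball of radius $2\sqrt{1-|x|^2}$.
\end{remark}

\begin{remark}\rm
For $d=1$ the theorem of \cite{Ch} also allows complex exponents and non-convex one-cut potentials. We do not treat these, nor hypersurfaces that meet each other or $\partial\mathcal S$. We use \eqref{charlier} once, to identify a universal constant.
\end{remark}

\subsection{Outline}
With $\nu^{-1}\ll\delta\ll r\ll1$, we follow the chain
\[
D_n(\vec0,\vec0,2|x|^2,0)\mapsto D_n(\vec0,\vec0,V,0)\mapsto D_n(\vec0,\vec0,V,g_r)\mapsto D_n(\vec0,\vec0,V,g_\delta)\mapsto D_n(\vec\alpha,\vec\beta,V,W).
\]
Section \ref{S2} contains a comparison identity for ellipses, and Section \ref{S3} the differential identities. In Section \ref{S4} we apply the comparison identity to the recurrence operators of the orthogonal polynomials. This shows that the degree is a pseudodifferential operator with symbol $\nu H$, and leads to a loop equation near each $\Sigma_j$. The first two arrows are treated in Section \ref{S5} and the last two in Section \ref{S6}. Standard semiclassical results are stated in the Appendix.

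Extremal ellipses were studied for unweighted convex bodies in \cite{BLM}, and Lemma \ref{comp} is modelled on Lempert's uniqueness argument for extremal discs \cite{Le}. The use of loop equations goes back to \cite{Jo}. Combining them with a separate treatment of the microscopic part of a singularity is an idea from \cite{BF,BDHK}.

\section{Orthogonal polynomials and extremal ellipses}\label{S2}
We first modify $V$ and $W$ near infinity. Let $\mathcal V(a)$ be the mean of $V\circ X_a$. It is convex, even and proper, and $2H(\Phi(a))=\partial_t\mathcal V(ta)|_{t=1}$. So $H\circ\Phi$ increases along rays, and the ellipses with $H\le2$ lie in a bounded set.

A polynomial $q$ of degree less than $n$ satisfies $|q(x)|\le(C+C|x|)^n\|q\|_{L^2(U)}$, where $U$ is a fixed ball away from the $\Sigma_j$. Since $V\ge c|x|-C$, the exterior of a large ball carries a fraction at most $e^{-n}$ of $\int|q|^2w$. We may therefore cut off $W$ and change $V$ outside a large ball, keeping $V$ convex. This changes $\log D_n$ by $\bigO(n^de^{-n})$ and preserves the ellipses with $H\le2$.

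Cut off $V$ and add a large multiple of a convex radial function which vanishes on that ball, has positive Hessian outside it, and is quadratic near infinity. We may thus assume from now on that
\begin{equation}\label{class}
V\in\{\text{quadratic polynomials}\}+C_c^\infty,\qquad c\le V''\le C,\qquad W\in C_c^\infty .
\end{equation}
Our estimates are uniform over bounded families of such $V$, and to any fixed order they involve finitely many derivatives of $V$. Put $h=1/\nu$. Replacing $V$ by $V-hW$, we may take $W=0$ until Section \ref{S5}.

Let $E_k\subset L^2(\R^d)$ consist of the functions $e^{-\nu V/2}q$ with $\deg q<k$. Let $P_k$ be the orthogonal projection on $E_{k+1}\ominus E_k$, and put
\[
N=\sum_kkP_k,\qquad \HH=h(N+\tfrac d2),\qquad \Pi=\sum_{k<n}P_k=1_{\{\HH<1\}},\qquad\Pi^\perp=1-\Pi .
\]
For an operator $T$ write $T(\theta)=e^{i\theta N}Te^{-i\theta N}$. The three-term recurrence says that
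\begin{equation}
x(\theta)=B+Ae^{i\theta}+A^*e^{-i\theta},
\end{equation}
where $A$ and $B$ are $d$-tuples of operators. Let $p=-ih\nabla$ and $J=\frac12\nabla V+ip$. Then $J(e^{-\nu V/2}q)=e^{-\nu V/2}h\nabla q$, so $J$ lowers the degree. Hence $J(\theta)$ has only negative frequencies, and $J(\theta)+J^*(\theta)=\nabla V(x(\theta))$. These are the relations that define $X_a$ and $J_a$. By Euler's identity $P_k(x\cdot J)P_k=hkP_k$, and taking self-adjoint parts gives
\begin{equation}\label{euler}
\HH=\frac1{4\pi}\int_0^{2\pi}(x\cdot\nabla V)(x(\theta))\,d\theta .
\end{equation}

\begin{lemma}\label{comp}
Let $y,j_-,j_+$ be smooth periodic functions with values in a Hilbert space. Suppose that $y$ has frequencies in $\{-1,0,1\}$, that $j_-$ has only negative frequencies and that $j_+$ has only positive ones. Suppose that $L(\theta)y(\theta)=j_-(\theta)+j_+(\theta)$, where $c\le L(\theta)\le C$. Put $\tilde y=y_1-y_{-1}e^{-i\theta}$, where $y_{\pm1}$ are Fourier coefficients of $y$. Let $\mathcal P$ be the projection on the frequencies $\{0,-1\}$. Then $\mathcal L=\mathcal PL\mathcal P\ge c$ on the range of $\mathcal P$, and
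\begin{equation}\label{compeq}
\mathcal L\tilde y=j_+(0)-j_-(0)e^{-i\theta}-\mathcal P\Big[\frac{L(\theta)-L(0)}{e^{i\theta}-1}\,y(0)\Big].
\end{equation}
\end{lemma}
\begin{proof}
We have $y=y(0)+(e^{i\theta}-1)\tilde y$. Hence
\[
(e^{i\theta}-1)L\tilde y=\big(j_+-j_+(0)\big)+\big(j_--j_-(0)\big)-\big(L-L(0)\big)y(0).
\]
Divide by $e^{i\theta}-1$ and apply $\mathcal P$. For $k\ge1$, the quotients of $e^{ik\theta}-1$ and $e^{-ik\theta}-1$ by $e^{i\theta}-1$ have projections $1$ and $-e^{-i\theta}$.
\end{proof}

Apply the lemma to $y=X_a-X_{a'}$, with $j_-=J_a-J_{a'}$, $j_+=\overline{j_-}$ and $L=\int_0^1V''(tX_a+(1-t)X_{a'})dt$. The right side of \eqref{compeq} is linear in $\Phi(a)-\Phi(a')$. Also $|L(\theta)-L(0)|\le C\min(1,(1+|a|+|a'|)|\theta|)$. Therefore
\[
|a-a'|\le C\log(2+|a|+|a'|)\,|\Phi(a)-\Phi(a')| .
\]
So $\Phi$ is an injective proper immersion, and thus a diffeomorphism of $\C^d$ onto $\R^{2d}$. We write $a(z)$ for its inverse and $X_z$ for $X_{a(z)}$.

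\section{Differential identities}\label{S3}
For a real function $u$, let $K_u$ be the orthogonal projection on $e^{u/2}E_n$, and put
\[
\F(u)=\log\det\big(\Pi e^u\Pi|_{E_n}\big)-\Tr\Pi u .
\]
The first term is the increase of $\log D_n$ when the weight is multiplied by $e^u$. Differentiating at $t=0$, and writing $K=K_u$, we get
\begin{align}
&\partial_t\F(u+tf)=\Tr(K-\Pi)f,\qquad\partial_tK_{u+tf}=\tfrac12(fK+Kf)-KfK,\label{d1}\\
&\Cov_u(f,f_1):=\partial_t\Tr K_{u+tf}f_1=\frac12\iint K(x,y)^2\big(f(x)-f(y)\big)\big(f_1(x)-f_1(y)\big)\,dx\,dy.\label{d2}
\end{align}

If an operator $T$ preserves $E_n$, then $\Tr K_ue^{u/2}Te^{-u/2}$ does not depend on $u$. We need a version of this that allows a defect of low rank. An operator has \emph{approximate rank} $\mathsf r$ if it differs by $\bigO(h^\infty)$, in norm, from an operator of rank at most $\mathsf r$.

\begin{lemma}\label{ranktrace}
Suppose that $|u|\le C\log\nu$, that $T$ and $e^{u/2}Te^{-u/2}$ have norm $\bigO(1)$, and that $\Pi^\perp T\Pi$ has approximate rank $\mathsf r$. Then
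$\Tr K_ue^{u/2}Te^{-u/2}-\Tr\Pi T=\bigO(\mathsf r\log\nu)+\bigO(h^\infty)$.
\end{lemma}
\begin{proof}
After changing $T$ by $\bigO(h^\infty)$, the rank is at most $\mathsf r$. The two traces are those of the operators $T_u=e^{-u/2}K_ue^{u/2}T$ and $T_0=\Pi T$ on $E_n$. These agree on $E_n\cap T^{-1}E_n$, which has codimension at most $\mathsf r$.

For $t$ in a small fixed complex disc, $1-tT_u$, $1-tT_0$ and their inverses have norm $\bigO(\nu^C)$. Indeed, $T_u$ has norm $\bigO(1)$ with respect to $\|e^{u/2}\cdot\|$. So $(1-tT_u)(1-tT_0)^{-1}$ is a perturbation of the identity of rank at most $\mathsf r$, and the logarithm of the modulus of its determinant is $\bigO(\mathsf r\log\nu)$. This logarithm is harmonic in $t$. Its gradient at $0$, which has length $|\Tr T_u-\Tr T_0|$, obeys the same bound.
\end{proof}

\section{Semiclassical analysis}\label{S4}
We write $\varphi^w$ for the semiclassical Weyl quantisation of a symbol $\varphi$, and $Z=(x,p)$ for the position and momentum operators.

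\begin{proposition}\label{pdo}
For real $\varphi\in C_c^\infty(\R)$, the operator $\varphi(\HH)$ is the Weyl quantisation of a real symbol. This symbol has an expansion in powers of $h^2$ with leading term $\varphi(H)$. The Hamiltonian flow of $H$ is $a\mapsto e^{i\theta}a$. Moreover $H$ is even in $p$, and $\partial_p^2H\ge c$.
\end{proposition}

\subsection{A priori bounds}
Put $\Lambda=1+hN$ and $\|\uu\|_M=\|\Lambda^M\uu\|$, and let $\mathcal H_M$ be the corresponding space. An operator $T$ is \emph{tempered} if there is $M_0$ such that $\|T\uu\|_M\le C_M\|\uu\|_{M+M_0}$ for all $M\ge0$, uniformly in small $h$.

\begin{lemma}\label{apriori}
\emph{(a)} The operators $Z$ are tempered. The operator $e^{i\xi\cdot x}$ is bounded on each $\mathcal H_M$, and $\|[\Lambda^M,e^{i\xi\cdot x}]\Lambda^{-M}\|\le Ch(1+|\xi|)^C$.

\emph{(b)} For $\varphi$ supported in a fixed compact set, the norm of $\varphi^w:\mathcal H_0\to\mathcal H_M$ is bounded by finitely many derivatives of $\varphi$, uniformly in $h$. An operator whose kernel is $\bigO(h^\infty)$ in the Schwartz space is $\bigO(h^\infty)$ from $\mathcal H_0$ to $\mathcal H_M$.
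\end{lemma}
\begin{proof}
(a) By \eqref{euler} and $x\cdot\nabla V\ge c|x|^2-C$, we have $\|xP_k\|^2\le C(1+hk)$. Since $x$ is tridiagonal, it is tempered, and $\|[\Lambda^M,x]\uu\|\le Ch\|\uu\|_{M-1/2}$. The bound for $e^{i\xi\cdot x}$ follows from Duhamel's formula by induction on $2M$, first with $\Lambda$ truncated at a large level. Duhamel's formula also shows that the $\theta$-derivatives of $e^{i\xi\cdot x(\theta)}$ are tempered, with constants polynomial in $\xi$. By \eqref{class}, the same is then true of $\nabla V(x(\theta))$ and its $\theta$-derivatives. Summing its negative modes shows that $J$, and hence $p$, is tempered.

(b) For $\zeta=\zeta_1+i\zeta_2\in\C^d$, let $e_\zeta$ be the positive multiple of $e^{-\nu V/2+\nu\zeta\cdot x}$ whose modulus has maximum $1$. This maximum is attained at the point $x_\zeta$ where $\nabla V=2\zeta_1$. The Taylor remainder of order $k$ of $e^{\nu\zeta\cdot x}$ is at most $2^{-k}e^{2\nu|\zeta||x|}$, so
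\begin{equation}\label{taylor}
\operatorname{dist}(e_\zeta,E_k)\le2^{-k}e^{C\nu(1+|\zeta|^2)} .
\end{equation}
In particular $\|e_\zeta\|_M\le C(1+|\zeta|)^{2M}$. Let $\varrho(x)=\int|e_\zeta(x)|\chi(|x-x_\zeta|)\,d\zeta_1$. By \eqref{class}, $\varrho\asymp h^{d/2}$, and its derivatives of order $k$ are $\bigO(h^{(d-k)/2})$. Fourier inversion gives
\[
\uu=\int c(\zeta)e_\zeta\,d\zeta_1d\zeta_2,\qquad c(\zeta)=(2\pi h)^{-d}\int e^{-i\nu\zeta_2\cdot y}\chi(|y-x_\zeta|)\frac{\uu(y)}{\varrho(y)}\,dy .
\]
If $\uu$ is $\bigO(h^\infty)$ in the Schwartz space, then $c$ is $\bigO(h^\infty)$ and decays rapidly. This proves the second claim.

If $\uu=\varphi^w\uu'$ with $\|\uu'\|\le1$, then $c=\bigO(h^{-C})$. Outside a fixed ball, integration by parts shows that $c$ is $\bigO(h^\infty)$ and decays rapidly. By \eqref{taylor}, for $R$ large, the component of $\uu$ of degree at least $Rn$ is $\bigO(h^\infty)$ in $\mathcal H_M$. On the remaining component $\Lambda$ is bounded.
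\end{proof}

\subsection{Global analysis: proof of Proposition \ref{pdo}}
\emph{Step 1: a class of operators.} Let $\A_k$ consist of the tempered operators $T$ such that
\[
T\varphi^w=\sum_{j<k}h^j(\mathcal D_j\varphi)^w+\bigO(h^k)\qquad\text{for all }\varphi\in C_c^\infty(\R^{2d}).
\]
Here the $\mathcal D_j$ are differential operators with smooth coefficients, and $\mathcal D_0$ is multiplication by a function, the principal symbol. The remainder is measured from $\mathcal H_0$ to each $\mathcal H_M$. For $\varphi$ supported in a given compact set, it must be controlled by finitely many derivatives of $\varphi$.

By Lemma \ref{apriori}, $\A_0$ contains all tempered operators. Clearly $\A_k$ is an algebra containing $Z$. Suppose that a matrix over $\A_k$ has a tempered inverse and an invertible principal symbol. Then the inverse is in $\A_k$, as one sees by inverting $\sum h^j\mathcal D_j$ order by order.

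If $x(\theta)\in\A_k$ has a real principal symbol, then $e^{i\xi\cdot x(\theta)}\in\A_k$, with constants polynomial in $\xi$. To see this, solve $\partial_t\varphi_t=i\xi\cdot\sum h^j\mathcal D_j\varphi_t$ modulo $h^k$, with $\varphi_0=\varphi$. The solution is $e^{it\xi\cdot\mathcal D_0}$ times a differential operator, polynomial in $t\xi$, applied to $\varphi$. Duhamel's formula and Lemma \ref{apriori}(a) bound the error.

\emph{Step 2: an exact identity.} Let $z=(x_0,p_0)$ and $\uu\in\bigcup_kE_k$. Apply Lemma \ref{comp} with
\[
y=(x(\theta)-X_z(\theta))\uu,\qquad j_-=(J(\theta)-J_{a(z)}(\theta))\uu,\qquad j_+=(J^*(\theta)-\overline{J_{a(z)}(\theta)})\uu,
\]
and $L(\theta)=\int_0^1V''\big(tx(\theta)+(1-t)X_z(\theta)\big)dt$. The components of $x(\theta)$ are commuting self-adjoint operators, so $c\le L\le C$ and $Ly=j_-+j_+$. Moreover
\[
y(0)=(x-x_0)\uu,\qquad j_\mp(0)=\tfrac12L(0)(x-x_0)\uu\pm i(p-p_0)\uu .
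\]
Solving \eqref{compeq} gives
\begin{equation}\label{hadamard}
A-a(z)=\Gamma(z)(Z-z)\qquad\text{for every }z\in\R^{2d},
\end{equation}
and a similar identity for $A^*-\overline{a(z)}$. The operator-valued matrix $\Gamma(z)$ is built from $\mathcal L^{-1}$, $L(0)$ and integrals of $\partial_\theta L$.

By Lemma \ref{apriori}(a), $\Lambda^M\mathcal L\Lambda^{-M}=\mathcal L+\bigO(h)$, so $\mathcal L^{-1}$ is tempered. Now suppose that $A,A^*\in\A_k$, with principal symbols $a,\bar a$ if $k\ge1$. Then $x(\theta)\in\A_k$, since $B=x-A-A^*$. Write $V''$ as a Fourier integral. Step 1 then shows that $\Gamma(z)$ and all its $z$-derivatives belong to $\A_k$, locally uniformly in $z$.

\emph{Step 3: induction on $k$.} For a smooth, compactly supported, operator-valued function $\Xi(z)=\int\hat\Xi(\zeta)e^{i\zeta\cdot z}d\zeta$, put
\[
\Xi\diamond\varphi=\int\hat\Xi(\zeta)\,(e^{i\zeta\cdot z}\varphi)^w\,d\zeta .
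\]
If $\Xi(z)=f(z)T$ with $f$ scalar, then $\Xi\diamond\varphi=T(f\varphi)^w$. We have $Z_\mu f^w=(z_\mu f+\frac{ih}2\sum_\sigma\epsilon_{\mu\sigma}\partial_\sigma f)^w$, where $\epsilon$ is the standard symplectic matrix. It follows that
\[
\big(\Xi\,(Z_\mu-z_\mu)\big)\diamond\varphi=\frac{ih}2\sum_\sigma\epsilon_{\mu\sigma}\big((\partial_\sigma\Xi)\diamond\varphi+\Xi\diamond\partial_\sigma\varphi\big).
\]
Multiply \eqref{hadamard} by a cutoff in $z$ equal to $1$ near $\supp\varphi$, and apply $\diamond\,\varphi$. The left side becomes $A\varphi^w-(a\varphi)^w$. The right side becomes $h$ times an expression that has an expansion modulo $h^k$, because $\hat\Xi(\zeta)\in\A_k$ with constants decaying rapidly in $\zeta$. Hence $A\in\A_{k+1}$, with principal symbol $a$. The same holds for $A^*$. Starting from $k=0$, we find that $x(\theta)$ belongs to every $\A_k$. By \eqref{euler} so does $\HH$, with principal symbol $H$.

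Thus, microlocally on any ball, $x(\theta)$ and $\HH$ are pseudodifferential operators with real symbols. The symbol of $x(\theta)$ solves the equations that define $X_z$, with $\nabla V(X)$ computed from exponentials in the Moyal product. The substitution $h\mapsto-h$ reverses this product, so it preserves the equations. A formal solution with leading term $X_z$ is unique. Indeed, the first nonzero coefficient of a difference of two solutions would satisfy \eqref{compeq} with zero right side. So the symbols of $x(\theta)$ and $\HH$ are even in $h$.

\emph{Step 4: functions of $\HH$.} Fix $R$, let $\Pi'=1_{\{\HH\le R\}}$, and take $R'$ large. Choose a self-adjoint pseudodifferential operator $\hat H$ which agrees microlocally with $\HH$ on $\{H\le R'+3\}$, and whose symbol exceeds $R'+2$ elsewhere. Let $Y=\varphi_0(\hat H)$, where $0\le\varphi_0\le1$, $\varphi_0=1$ on $[-1,R']$ and $\supp\varphi_0\subset(-2,R'+1)$.

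Then $(\HH-\hat H)Y=\bigO(h^\infty)$, so $[\HH,Y]=\bigO(h^\infty)$. The eigenvalues of $\HH$ are $h$ apart, so $[\Pi',Y]=\bigO(h^\infty)$. By Lemma \ref{apriori}, $\|Z\Pi'\|\le C_R$. Hence $\|(1-Y)\Pi'\|\le\frac12$ if $R'$ is large. It follows that $(1-Y)^M\Pi'=\bigO(h^\infty)$ for $M=\lceil\log^2n\rceil$. So $\Pi'$ is microlocalised in $\{H\le R'+1\}$.

Duhamel's formula now gives $\varphi(\HH)=\varphi(\hat H)+\bigO(h^\infty)$ when $\supp\varphi\subset(-\infty,R)$. Since $Z$ is tempered, the kernel of the remainder is polynomially bounded in the Schwartz space. By interpolation it is $\bigO(h^\infty)$ there. The symbol of $\varphi(\hat H)$ is even in $h$, by the symmetry used in Step 3.

Taking principal symbols in $[N,A]=A$ gives $\{H,a\}=ia$, which identifies the flow. Replacing $a$ by $\bar a$ shows that $H$ is even in $p$. Finally, vary $p$ by $\delta p$ at fixed $x$, and let $y$ be the resulting variation of $X_z$. Then \eqref{compeq} reads $\mathcal L\tilde y=-i(1+e^{-i\theta})\delta p$. Also $i\tilde y(0)=y'(0)=\partial_p^2H\,\delta p$, by Hamilton's equations. Therefore $\delta p\cdot\partial_p^2H\,\delta p=\langle\tilde y,\mathcal L\tilde y\rangle\ge c|\delta p|^2$.\hfill$\Box$

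\medskip
We can now apply the Appendix to $\varphi(\HH)$, where $\varphi$ is the identity on a large interval and is eventually constant. Above $\mathcal S$ we have $\partial_pH\ne0$ on $\{H=1\}$. So (A3) gives, uniformly for $x$ in compact subsets of $\mathcal S$ and $|hk-1|$ small,
\begin{equation}\label{weyl}
P_k(x,x)=\bigO(\nu^{d-1}),\qquad\Pi(x,x)=\nu^d\psi(x)+\bigO(\nu^{d-1}).
\end{equation}
Smoothing $1_{\{\HH<1\}}$ on the scale $h^{1/4}$ changes its kernel in the bulk by $\bigO(\nu^dh^{1/4})$, by \eqref{weyl} and the Cauchy-Schwarz inequality. So (A1) gives
\begin{equation}\label{kernel}
\Pi(x,y)=\Pi_x(x-y)+\bigO\big(\nu^d(h^{1/4}+|x-y|)\big),\qquad\Pi_x(y)=\frac1{(2\pi h)^d}\int_{B_x}e^{i\nu p\cdot y}dp .
\end{equation}

\subsection{Local analysis near $\Sigma_j$}
Fix $j$. Write $s=s_j$, and let $v=\nabla s\cdot\partial_pH$ be the normal velocity. For $h^{1/4}\le\kappa\le1$, let $S(\kappa)$ be the class of symbols supported in a fixed compact set whose derivatives of order $k$ are $\bigO(\kappa^{-k})$. In this subsection $\varepsilon>0$ is arbitrary and fixed.

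\begin{lemma}\label{nonstat}
Let $b\in S(\kappa)$, $h|\xi|\le h^\varepsilon\kappa$ and $\Delta\ge\max(\kappa|\xi|,h^{-\varepsilon}/\kappa)$. If $|l-k-\xi v|\ge\Delta$ on $\supp b$, then $P_l\,b^we^{i\xi s}P_k=\bigO(h^\infty)$.
\end{lemma}
\begin{proof}
By Egorov's theorem for the Hamiltonian $s$, microlocally $[N,e^{i\xi s}]=\xi v_\xi^we^{i\xi s}$, with $v_\xi=v+\bigO(h+h|\xi|)$. So for $b_1\in S(\kappa)$ supported in $\supp b$,
\[
(l-k)b_1^we^{i\xi s}-[N,b_1^we^{i\xi s}]=\big((l-k-\xi v)b_1+b_2\big)^we^{i\xi s}+\bigO(h^\infty).
\]
Here $b_2\in(h\xi^2+h|\xi|/\kappa+1/\kappa)S(\kappa)$ is supported in $\supp b$, and this prefactor is $\bigO((h^\varepsilon+h^{1/2})\Delta)$. Division by $l-k-\xi v$ maps symbols in $S(\kappa)$ with this support into $\Delta^{-1}S(\kappa)$. By iteration we can choose $b_1$ so that the right side is $b^we^{i\xi s}$, up to any given power of $h$. The left side vanishes between $P_l$ and $P_k$.
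\end{proof}

\begin{lemma}\label{lowrank}
Let $b\in S(\kappa)$, with $|v|\le C\kappa$ on $\supp b$. Let $f=f(s)$ be polynomially bounded in $\nu$. Suppose that, up to $\bigO(h^\infty)$, $f$ is supported in $|s|\le\rho$ and $\hat f$ is supported in $|\xi|\le\Xi$. If
\[
\Xi\rho\ge h^{-\varepsilon},\qquad\Xi\kappa^2\ge h^{-\varepsilon},\qquad h\Xi\le h^\varepsilon\kappa,
\]
then $\Pi^\perp b^wf\,\Pi$ has approximate rank $\bigO(\kappa\Xi\rho\,\nu^{d-1})$.
\end{lemma}
\begin{proof}
Let $\Delta=C'\kappa\Xi$ with $C'$ large, and put $T=\chi((N-n)/\Delta)\,b^wf$. By Lemma \ref{nonstat}, $\Pi^\perp b^wf\,\Pi=\Pi^\perp T\Pi+\bigO(h^\infty)$. The rank of $T$ is $\bigO(\Delta\nu^{d-1})$, so we may assume that $\rho$ is small.

Write $\chi((N-n)/\Delta)$ as an integral of $e^{i\theta N}$. Up to $\bigO(h^\infty)$, only $|\theta|\le h^{-\varepsilon/2}/\Delta\le\kappa$ contributes. Microlocally, $e^{-i\theta N}se^{i\theta N}-s$ has symbol $-\theta(v+\bigO(\theta)+\bigO(h))$. So for $b_1\in S(\kappa)$ supported in $\supp b$,
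\[
[s,e^{i\theta N}b_1^w]=e^{i\theta N}b_2^w+\bigO(h^\infty),\qquad b_2\in(\kappa|\theta|+h/\kappa)S(\kappa)\subset h^{\varepsilon/2}\rho\,S(\kappa),
\]
with $b_2$ again supported in $\supp b$. Hence the $M$-fold commutator of $s$ with $e^{i\theta N}b^w$ is $\bigO((h^{\varepsilon/2}\rho)^M)$. This gives $1_{|s|>2\rho}\,e^{i\theta N}b^w\,1_{|s|\le\rho}=\bigO(h^\infty)$. Therefore
\[
T=ST+\bigO(h^\infty),\qquad S=1_{|N-n|\le\Delta}\,1_{|s|\le2\rho}.
\]
By \eqref{weyl}, $\|S\|_{\rm HS}^2=\bigO(\Delta\rho\,\nu^{d-1})$. Split $S=S_1+S_2$, with $\|S_2\|\le\frac12$ and $\operatorname{rank}S_1\le4\|S\|_{\rm HS}^2$. Then $T=(1-S_2)^{-1}S_1T+\bigO(h^\infty)$.
\end{proof}

We call $u=\sum_jU_j(s_j)$ \emph{admissible at scale} $\delta\in[h^2,1]$ if
\[
|U_j^{(k)}(s)|\le C_k(|s|+\delta)^{-k}\qquad\text{for all }k\ge1,\ s\in\R .
\]
The constants $C_k$ are fixed and depend only on $\vec\alpha,\vec\beta,\chi$. For example, $u_r$ is admissible at every scale $\delta\le r$. Adding a constant to $u$ does not change $K_u$, so we may assume $|u|\le C\log\nu$.

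\begin{lemma}\label{locallaw}
If $u$ is admissible, the trace norm of $K_u-\Pi$ is $\bigO(\nu^{d-1+\varepsilon})$.
\end{lemma}
\begin{proof}
It suffices to show that $\Pi^\perp e^{u/2}\Pi$ has approximate rank $\bigO(\nu^{d-1+\varepsilon})$. For then, up to $\bigO(h^\infty)$, the ranges of $K_u$ and $\Pi$ share a subspace of that codimension. This approximate rank is subadditive under sums and products of multiplication operators, so we treat one factor $e^{U_j(s)/2}$.

Split this factor into $\bigO(\log\nu)$ pieces supported where $|s|\asymp\rho$, with $\rho\ge h^{1-\varepsilon}$ dyadic, and a piece $f_0$ supported in $|s|\le h^{1-\varepsilon}$. Fix $b_*\in C_c^\infty(\R^{2d})$ equal to $1$ on $\{H\le2\}$. For a dyadic piece $f$ we have $f\Pi=b_*^wf\Pi+\bigO(h^\infty)$. Lemma \ref{lowrank} applies with $\kappa=1$ and $\Xi\asymp h^{-\varepsilon/3}/\rho$.

For the last piece, $\Pi f_0=\Pi T+\bigO(h^\infty)$ with $T=b_*^wf_0$. Here $T=ST+\bigO(h^\infty)$, where $S=1_{\{\HH\le R\}}1_{|s|\le2h^{1-\varepsilon}}$ and $R$ is large. Since $\|S\|_{\rm HS}^2=\bigO(\nu^{d-1+\varepsilon})$, we conclude as in the previous proof.
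\end{proof}

\subsection{A loop equation}
Let $\tilde f$ denote the Hilbert transform of $f$, with Fourier multiplier $-i\sgn\xi$. Put
\[
q(f,U)=-\frac1{2\pi}\int\tilde f\,U'\,ds=\frac1{4\pi^2}\int|\xi|\,\hat f\,\overline{\hat U}\,d\xi .
\]
This form is invariant under dilations. We fix a large constant $C_0$, then a small $\eta>0$, and set
\begin{equation}\label{scales}
\delta_0=h^{1+\eta},\qquad\delta_1=h^{1-C_0\eta}.
\end{equation}

\begin{proposition}\label{loop}
Let $f_*\in C_c^\infty(\R)$ be real and fixed, and let $f=f_*(s_j/\rho)$ with $\delta_1\le\rho\le h^{C_0\eta}$. Let $u$ be admissible at a scale $\delta\ge\delta_0$. Assume that $\delta\ge\delta_1$ or that $f_*$ is even. Then
\[
\Tr(K_u-\Pi)f=\nu^{d-1}\big(|\varpi_j|\,q(f,U_j)+\bigO(h^{\eta/2})\big).
\]
\end{proposition}
\begin{proof}
In this proof the exponents $C$ do not depend on $C_0$. Write $U=U_j$.

\emph{Removing low frequencies.} Multiply $\hat f$ by $1-\chi(\xi\rho h^{-\eta})$. This changes $f$ by $\bigO(h^\eta)$ uniformly, and it changes $\tilde f$ by $\bigO(\min(h^\eta,\rho/|s|))$. By Lemma \ref{locallaw}, both sides of the claim change by less than the error term.

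Now $f=f^++f^-$, where $\hat f^\pm$ is supported in $\pm\xi\ge h^\eta/2\rho$, and $f^+-f^-=i\tilde f$. Up to $\bigO(h^\infty)$, $f^\pm$ is supported in $|s|\le h^{-2\eta}\rho$ and $\hat f^\pm$ in $|\xi|\le h^{-\eta}/\rho$. We have $\tilde f=\bigO(1)$ and $\tilde f'=\bigO(1/\rho)$, and $\tilde f(0)=0$ if $f_*$ is even. So in both cases of the proposition
\begin{equation}\label{vanish}
|\tilde f(s)|\le C(|s|+\delta)/\delta_1 .
\end{equation}

\emph{An operator that almost preserves $E_n$.} Let $\kappa=h^{4\eta}$. Let $\Theta$ be smooth, with $\Theta(t)=\sgn t$ for $|t|\ge2$. Put $\sigma=\Theta(v/\kappa)b_*$ and
\[
T=f-i\sigma^w\tilde f=(1-\sigma^w)f^++(1+\sigma^w)f^- .
\]
On $\{H\le2\}$, the symbol $1\mp\sigma$ is the sum of a symbol supported in $\{\pm v\le-\kappa\}$ and one supported in $\{|v|\le2\kappa\}$. The first contributes $\bigO(h^\infty)$ to $\Pi^\perp T\Pi$, by Lemma \ref{nonstat}. The second contributes an operator of approximate rank $\bigO(\kappa h^{-3\eta}\nu^{d-1})$, by Lemma \ref{lowrank}. Both lemmas apply if $C_0\ge12$. So $\Pi^\perp T\Pi$ has approximate rank $\bigO(h^\eta\nu^{d-1})$.

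\emph{Conjugation.} We have $e^{u/2}Te^{-u/2}=T+Y$, where
\[
Y(x,y)=-i\big(e^{(u(x)-u(y))/2}-1\big)\,\sigma^w(x,y)\,\tilde f(s(y)).
\]
Up to $\bigO(h^\infty)$, this kernel is supported where $y$ is near $\Sigma_j$ and $|x-y|\le h^{1-5\eta}$. There $|x-y|/\delta\le h^{-6\eta}$, and admissibility gives
\begin{equation}\label{exp}
e^{(u(x)-u(y))/2}-1=\tfrac12\nabla u(y)\cdot(x-y)+\bigO\Big(\frac{h^{2-C\eta}}{(|s(y)|+\delta)^2}\Big)=\bigO\Big(\frac{h^{1-C\eta}}{|s(y)|+\delta}\Big).
\end{equation}
The integral of $|\sigma^w(x,y)|$ in either variable is $\bigO(\kappa^{-d})$. By \eqref{vanish} and Schur's test, $\|Y\|\le h^{1-C\eta}/\delta_1$. The same bound holds for $\|[\sigma^w,\tilde f]\|$. We fix $C_0$ so large that this is at most $h^\eta$.

Apply Lemma \ref{ranktrace} and take real parts. The self-adjoint part of $T$ is $f-\frac i2[\sigma^w,\tilde f]$. By Lemma \ref{locallaw}, we may drop the commutator and replace $\Tr K_uY$ by $\Tr\Pi Y$. This gives
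\[
\Tr(K_u-\Pi)f=-\Re\Tr\Pi Y+\bigO(\nu^{d-1}h^{\eta/2}).
\]

\emph{Evaluation.} Insert \eqref{exp} and \eqref{kernel} in $\iint Y(x,y)\Pi(y,x)\,dx\,dy$. By \eqref{vanish}, the remainder in \eqref{exp} contributes $\bigO(\nu^dh^{2-C\eta}\delta_1^{-1}\log\nu)$. The remainder in \eqref{kernel} contributes $\bigO(\nu^{d-1}h^{1/4-C\eta})$, as does freezing the position variable of $\sigma$ at $y$. The kernel $(x-y)\sigma^w(x,y)$ has symbol $ih\partial_p\sigma$. Hence, with an admissible error,
\[
\Tr\Pi Y=\frac h2\,\frac1{(2\pi h)^d}\int\tilde f(s)\,U'(s)\int_{B_y}\nabla s\cdot\partial_p\sigma\,dp\,dy .
\]
Compute the inner integral along the chords of $B_y$ parallel to $\nabla s$. Since $\partial_p^2H\ge c$, the values of $v$ at the two ends of a chord of length $\ell$ have opposite signs and modulus at least $c\ell/2$. So a chord contributes exactly $2$, unless $\ell=\bigO(\kappa)$. By convexity, the exceptional chords have measure $\bigO(\kappa)$. Replacing $y$ by the nearest point of $\Sigma_j$ costs $\bigO(|s|)$. Since $\int|\tilde fU'|=\bigO(\log\nu)$, we obtain
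$\Tr\Pi Y=\nu^{d-1}\big(\frac{|\varpi_j|}{2\pi}\int\tilde fU'ds+\bigO(h^{\eta/2})\big)$.
\end{proof}

\section{Integration in $V$ and $W$}\label{S5}
\begin{lemma}\label{smooth}
If $f$ is smooth and polynomially bounded, then $\nu^{-d}\Tr\Pi f$ has an expansion in powers of $h^2$, with leading term $\int f\psi$. If $f\in C_c^\infty$ is real, then $\Cov_0(f,f)=\nu^{d-1}Q(f)+\bigO(\nu^{d-2})$. The remainders are controlled by finitely many derivatives of $f$.
\end{lemma}
\begin{proof}
Choose $\phi$ with $\hat\phi\in C_c^\infty(-2\pi,2\pi)$ and $\sum_l\hat\phi(\theta+2\pi l)=1$. Then $P_k=\phi(N-k)$. All orbits with $H>0$ have minimal period $2\pi$. So (A2) gives, for a pseudodifferential operator $T$,
\begin{equation}\label{level}
\Tr P_kT\sim\nu^{d-1}\sum_jh^jc_j\big(h(k+\tfrac d2)\big),
\end{equation}
as long as $hk$ stays in a compact subset of $(0,\infty)$. For $T=f$ the odd $c_j$ vanish, by Proposition \ref{pdo}.

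Write $\Pi=\varphi(\HH)+(1-\varphi(\HH))\Pi$, where $\varphi=1$ near $0$ and $\supp\varphi\subset(-1,1)$. The first term has an even expansion, by Proposition \ref{pdo}. For the second, sum \eqref{level} over the energies $1-\frac h2,1-\frac{3h}2,\dots$. This is a midpoint rule, so the Euler-Maclaurin formula produces only even powers of $h$.

Next write $f(x(\theta))=\sum_lf_le^{il\theta}$. Then
\[
\Cov_0(f,f)=\|\Pi^\perp f\Pi\|_{\rm HS}^2=\sum_{l\ge1}\ \sum_{n-l\le k<n}\Tr P_kf_l^*f_l .
\]
By Egorov's theorem, $f_l$ is microlocally pseudodifferential, with principal symbol $\hat f_l$ and seminorms decaying rapidly in $l$. Now apply \eqref{level}.
\end{proof}

By \eqref{d1}, $\partial_t\log D_n(\vec0,\vec0,V_t,0)=-\nu\Tr\Pi_t(V-2|x|^2)$, where $\Pi_t$ is the projection for $V_t$. Integrating the expansion of Lemma \ref{smooth} over $t\in[0,1]$ proves Theorem \ref{free}.

Now apply Taylor's formula to $t\mapsto\log D_n(\vec0,\vec0,V,tg_r)$. As in Section \ref{S2}, $g_r$ may be cut off outside a large ball. The second derivative is the variance of $g_r$ for the potential $V-htg_r$. The ellipses, and hence $Q$, depend smoothly on the potential. Since $\|g_r\|_{C^k}=\bigO(r^{-k})$ for $k\ge1$, Lemma \ref{smooth} gives a constant $M$ such that, for $r\ge h^{1/M}$,
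\begin{equation}\label{szego}
\log\frac{D_n(\vec0,\vec0,V,g_r)}{D_n(\vec0,\vec0,V,0)}=\nu^d\int g_r\psi\,dx+\frac{\nu^{d-1}}2Q(g_r)+\bigO(\nu^{d-2}r^{-M}).
\end{equation}

\section{Integration across the scales}\label{S6}
From now on $\Pi$, $K_u$ and $\F$ refer to the potential $V-hW$. This changes $H$ only by $\bigO(h)$. Write $u_0=\log\omega$. In addition to \eqref{scales}, we use
\[
r=h^{C_0\eta},\qquad\delta_2\in[h^{-\eta}\delta_1,\,2h^{-\eta}\delta_1].
\]
The exponents $C$ may now depend on $C_0$, and $\eta$ is small compared with all of them and with $1/(C_0M)$. By the definition of $\F$ and \eqref{weyl},
\begin{equation}\label{split}
\log\frac{D_n(\vec\alpha,\vec\beta,V,W)}{D_n(\vec0,\vec0,V,g_r)}=\F(u_0)-\F(u_r)+\nu^d\int(g-g_r)\psi\,dx+\bigO(r\nu^{d-1}).
\end{equation}

\subsection{Scales below $\delta_0$}\label{sub}
We claim that
\begin{equation}\label{step1}
\F(u_0)=\F(u_{\delta_0})+o(\nu^{d-1}).
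\end{equation}
Let $u=u_{\delta_0}+t(u_0-u_{\delta_0})$ with $0\le t\le1$, and put $\omega_h=\prod_j(|s_j|+h)^{\alpha_j}$. Every $\uu\in E_n$ equals $b_*^w\uu+\bigO(h^\infty)\|\uu\|$. Also $\omega_h(x)/\omega_h(y)\le C(1+\nu|x-y|)^C$. So for each $k$,
\begin{equation}\label{mean}
|\uu(x)|^2\omega_h(x)\le C_k\nu^d\int\frac{|\uu(y)|^2\omega_h(y)}{(1+\nu|x-y|)^k}\,dy+\bigO(h^\infty)\|\uu\|^2 .
\end{equation}
Integrate this over the strips $|s_j|\le ch$, with $c$ small. We find that they carry at most half of $\int|\uu|^2\omega_h$. Outside the strips $e^u\asymp\omega_h$, so $\int|\uu|^2\omega_h\le C\int|\uu|^2e^u$. By \eqref{mean} again, $K_u(x,x)\le C\nu^de^{u(x)}/\omega_h(x)$.

Near $\Sigma_j$ we have $u_0-u_{\delta_0}=(\chi\gamma_j)(s_j/\delta_0)$. Now \eqref{d1} bounds the difference in \eqref{step1} by $C\nu^{d-1}\sum_j(h^\eta+h^{\eta(1+\alpha_j)})$, which proves the claim.

\subsection{Scales between $\delta_2$ and $r$}
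We have $-\rho\partial_\rho\gamma_{j,\rho}=f_j(s/\rho)$, where $f_j(s)=s\gamma_{j,1}'(s)-\alpha_j$ has compact support. For $\xi\ne0$, $\hat f_j=-(\xi\hat\gamma_{j,1})'$. Hence
\[
q(f_j,\gamma_{j,1})=-\int_0^\infty\mathfrak m_j'\,d\xi=\lambda_j .
\]
Use \eqref{d1} and Proposition \ref{loop} with $u=u_\rho$, and integrate in $\rho$. For $\delta_1\le\rho_1\le\rho_2\le r$ we get
\begin{equation}\label{step2}
\F(u_{\rho_1})-\F(u_{\rho_2})=\nu^{d-1}\Big(C_3\log\frac{\rho_2}{\rho_1}+\bigO(h^{\eta/3})\Big).
\end{equation}

This also shows that the limit in \eqref{C4} exists. Compare \eqref{step2} with \eqref{szego}, using \eqref{weyl}, for $\rho_1,\rho_2\in[r^2,r]$. We find that $\frac12Q(g_\rho)+C_3\log\rho$ oscillates by $\bigO(h^{\eta/3})$ on this interval. Taking $n=2^k$ gives overlapping intervals with summable oscillations.

\subsection{Separation of the microscopic part}
Put $q_j=q(\chi\gamma_j,\gamma_{j,1})$. We claim that
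\begin{equation}\label{step3}
\F(u_{\delta_0})=\F(u_{\delta_2})+\F(u_{\delta_0}-u_{\delta_2})+\nu^{d-1}\sum_j|\varpi_j|\,q_j+o(\nu^{d-1}).
\end{equation}
Write $\phi_1=u_{\delta_0}-u_{\delta_1}$ and $\phi_2=u_{\delta_1}-u_{\delta_2}$. By \eqref{d1} and \eqref{d2}, the quantity $\F(u_{\delta_0})-\F(u_{\delta_2})-\F(\phi_1+\phi_2)$ equals
\begin{equation}\label{mixed}
\int_0^1\Tr\big(K_{t\phi_2+u_{\delta_2}}-K_{t\phi_2}\big)\phi_2\,dt+\int_0^1\!\!\int_0^1\Cov_{\phi_2+t\phi_1+t'u_{\delta_2}}(\phi_1,u_{\delta_2})\,dt\,dt' .
\end{equation}
In the first term the exponents are admissible at scale $\delta_1$, and $\phi_2=\sum_j\int_{\delta_1}^{\delta_2}f_j(s_j/\rho)\,d\rho/\rho$. By Proposition \ref{loop}, this term is
\[
\nu^{d-1}\Big(\sum_j|\varpi_j|\,q(\gamma_{j,\delta_1}-\gamma_{j,\delta_2},\gamma_{j,\delta_2})+o(1)\Big).
\]
By dilation invariance and $\delta_1/\delta_2\to0$, the $j$-th value of $q$ tends to $q_j$.

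It remains to show that the second term of \eqref{mixed} is negligible. Let $u$ be one of the exponents in it; $u$ is admissible at scale $\delta_0$. Fix $j$, and put $\phi=\chi(s_j/2\delta_1)$ and $f=\chi(2s_j/\delta_2)$. Since $\phi(1-f)=0$, \eqref{d2} gives
\[
I(t):=\Cov_{u+t\phi}(\phi,f)=\big\|\phi^{1/2}K_{u+t\phi}(1-f)^{1/2}\big\|_{\rm HS}^2 .
\]
By \eqref{d1}, the $t$-derivative of the operator inside the norm is that same operator multiplied on the left by $\frac12\phi-\phi^{1/2}K_{u+t\phi}\phi^{1/2}$. So $|I'|\le CI$. The profile of $f$ is even, so Proposition \ref{loop} applies at scale $\delta_0$. It gives
\[
I(0)\le C\int_0^1I\,dt=C\Tr(K_{u+\phi}-K_u)f\le C\nu^{d-1}\big(|q(f,\phi)|+h^{\eta/2}\big)\le C\nu^{d-1}h^{\eta/2},
\]
because $q(f,\phi)=\bigO(\delta_1/\delta_2)$.

The part of $\phi_1$ near $\Sigma_j$ is supported in $\{\phi=1\}$. After subtracting a constant, $u_{\delta_2}$ is supported in $\{f=0\}$. Both are $\bigO(\log\nu)$. So their covariance is $\bigO(I(0)\log^2\nu)=o(\nu^{d-1})$, and \eqref{step3} follows.

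\subsection{The microscopic part}
Let $S_T$ be the operator on $L^2(\R)$ with kernel $\frac{\sin(T(s-s')/2)}{\pi(s-s')}$, and put
\[
\F_j^{\sin}(T)=\log\det\big(1+(e^{\chi\gamma_j}-1)S_T\big)-\frac T{2\pi}\int\chi\gamma_j\,ds .
\]
This function is continuous on $[0,\infty)$. With $u_*=u_{\delta_0}-u_{\delta_2}$, we claim that
\begin{equation}\label{step4}
\F(u_*)=\nu^{d-1}\sum_j\int\F_j^{\sin}(\nu\ell\delta_2)\,d\varpi_j+o(\nu^{d-1}).
\end{equation}
The function $u_*$ is supported in the strips $|s_j|\le\delta_2$, and $e^{|u_*|}\le h^{-C\eta}$. For an operator $0\le K\le1$ let
\[
\F(u_*;K)=\log\det\big(1+(e^{u_*}-1)K\big)-\Tr u_*K ,
\]
so that $\F(u_*)=\F(u_*;\Pi)$. The derivative of the logarithm in a direction $\dot K$ is $\Tr\mathcal M\dot K$, and its second derivative is $-\Tr(\mathcal M\dot K)^2$. Here $\mathcal M=(1+(e^{u_*}-1)K)^{-1}(e^{u_*}-1)$ acts on $L^2(\supp u_*)$. We have $\|\mathcal M\|\le h^{-C\eta}$, because $1-K+K^{1/2}e^{u_*}K^{1/2}\ge\min e^{u_*}$.

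\emph{Cutting into cubes.} Partition $\R^d$ into cubes of side $\delta_3=h^{1-C_1\eta}$. Interpolate linearly between $\Pi$ and its block diagonal part. The first derivative vanishes at the block diagonal end. So replacing $\F(u_*)$ by the sum of $\F(u_*1_{\mathcal Q};\Pi)$ over the cubes $\mathcal Q$ costs at most $h^{-C\eta}$ times the squared Hilbert-Schmidt norm of the off-diagonal blocks on $\supp u_*$. Averaged over translations of the grid, this cost is at most
\[
h^{-C\eta}\int_{\supp u_*}\int\Pi(x,y)^2\min(1,|x-y|/\delta_3)\,dy\,dx .
\]
Here $C$ does not depend on $C_1$. Put $\delta'=\sqrt{h\delta_3}$. Since $B_x$ is convex, $\int_{|y|>\delta'}\Pi_x(y)^2dy\le C\nu^dh/\delta'$. We also have $\int\Pi(x,y)^2dy=\Pi(x,x)$ and $\int\Pi_x^2=\nu^d\psi(x)$. With \eqref{weyl} and \eqref{kernel}, these give the same tail bound for $\Pi(x,y)$ when $\eta$ is small. So the cost is $\bigO(h^{-C\eta}\delta_2\nu^d\sqrt{h/\delta_3})$. It is $o(\nu^{d-1})$ once $C_1$ is fixed large enough.

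\emph{Freezing.} Consider a cube that meets the $j$-th strip, and let $x_0\in\Sigma_j$ be the point nearest to its centre. Replace $\Pi(x,y)$ by $\Pi_{x_0}(x-y)$, and $s_j$ by its linearisation at $x_0$. On the cube, the kernel changes by $\bigO(\nu^dh^{1/4})$ and $u_*$ changes by $\bigO(\delta_3^2/\delta_0)$. The cube has volume $h^{d-C\eta}$.

Write $\mathcal M=(e^{u_*}-1)(1-K\mathcal M)$. Then $\Tr\mathcal M\dot K$ is bounded in terms of the diagonal of $\dot K$ and $\|K\|_{\rm HS}\|\dot K\|_{\rm HS}$. The derivative in $u_*$ is bounded by $h^{-C\eta}\|\dot u_*\|_\infty\Tr K$. So the contribution of the cube changes by $\bigO(h^{1/4-C\eta})$. There are $\bigO(\delta_3^{1-d})$ such cubes, so the total change is $o(\nu^{d-1})$.

\emph{Reassembling.} Write the average over the grid as an integral over the centre $x_0+t\nabla s_j(x_0)$ of a cube. The Jacobian is $1+\bigO(\delta_3)$. For fixed $x_0$, apply the cutting estimate to the frozen model, on a slab whose width along the tangent plane tends to infinity. It identifies the integral over $t$, up to $o(\nu^{d-1})$, with the value of $\F$ per unit area for the infinite slab.

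The frozen model is invariant under tangential translations. By the first Szeg\H o theorem, its value per unit area is the integral of the values on the fibres, against $(2\pi h)^{1-d}dp'$. The fibre over $p'$ is the projection on a frequency interval of length $\nu\ell(x_0,p')$, which is $S_{\nu\ell}$ up to a gauge transformation. Its range consists of functions with bandwidth $\bigO(\nu)$, and these satisfy \eqref{mean} uniformly in $\ell$. So the argument of Subsection \ref{sub} removes the regularisation at scale $\delta_0$, at a cost $o(1)$. A dilation by $\delta_2$ gives \eqref{step4}.

\subsection{Proof of Theorem \ref{main}}
Combining \eqref{szego}, \eqref{split}, \eqref{step1}, \eqref{step2}, \eqref{step3} and \eqref{step4}, we obtain
\begin{multline}\label{total}
\log\frac{D_n(\vec\alpha,\vec\beta,V,W)}{D_n(\vec0,\vec0,V,0)}=C_2\nu^d+\nu^{d-1}\Big(\frac12Q(g_r)+C_3\log r\Big)\\
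+\nu^{d-1}\sum_j\int\big(\F_j^{\sin}(\nu\ell\delta_2)+q_j-\lambda_j\log\delta_2\big)\,d\varpi_j+o(\nu^{d-1}).
\end{multline}
The function $\F_j^{\sin}$ does not depend on $d$ or $V$. We find its asymptotics from the case $d=m=1$, $V=2x^2$, $g(x)=\gamma_j(x)$, and drop the index $j$. In this case $\ell=4$ and $Q(g_r)=\sum_{k\ge1}k|c_k|^2$, where the $c_k$ are the Fourier coefficients of $\gamma_r(\cos\theta)$.

The coefficients of $\gamma(\cos\theta)$ equal $\frac1{2\pi}\big(i^k\hat\gamma(k)+i^{-k}\hat\gamma(-k)\big)$ for $k\ge1$, where $\hat\gamma(\xi)=-\pi\alpha/|\xi|-2\pi\beta/\xi$. In the subtracted term $(\chi\gamma)(\cos\theta/r)$, linearise $\cos\theta$ at $\pm\pi/2$. This changes the $H^{1/2}$ seminorm by $\bigO(r)$. Let $\mathfrak m_+$ and $\mathfrak m_-$ be the parts of $\mathfrak m$ that come from the even and the odd part of $\gamma$. Then $\mathfrak m_+(0+)=\alpha^2/4$ and $\mathfrak m_-(0+)=-\beta^2$, and
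\begin{align*}
\tfrac12Q(g_r)&=\sum_{k\text{ even}}\frac2k\,\mathfrak m_+(kr)+\sum_{k\text{ odd}}\frac2k\,\mathfrak m_-(kr)+o(1)\\
&=\tfrac{\alpha^2}4\big(\gamma_E-\log2r\big)-\beta^2\big(\gamma_E-\log\tfrac r2\big)-\int_0^\infty\mathfrak m'\log\xi\,d\xi+o(1)\\
&=-\lambda\log r-\mathfrak c-\big(\tfrac{\alpha^2}4+\beta^2\big)\log2+o(1).
\end{align*}
Comparing \eqref{total} with \eqref{charlier} now gives
\begin{equation}\label{sine}
\F^{\sin}(T)+q=\lambda\log T+\log\mathcal G+\mathfrak c+o(1)
\end{equation}
for $T=4n\delta_2$. As $n$ and $\delta_2$ vary, these values cover all large $T$.

Return to the general case. By \eqref{sine} and continuity, $\F_j^{\sin}(\nu\ell\delta_2)-\lambda_j\log(\nu\ell\delta_2)$ is $\bigO(1+|\log\ell|)$. This bound is integrable, since $\varpi_j\{\ell\le t\}=\bigO(t)$. Inserting \eqref{sine} in \eqref{total} and using dominated convergence proves the asymptotic formula. The determinant does not depend on $\chi$, so neither does the limit in \eqref{C4}.\hfill$\Box$

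\section{Appendix}
Let $\hat H$ be the Weyl quantisation of a real symbol with an expansion $H+hH_1+\cdots$. Suppose that the symbol is a constant plus a Schwartz function, and that this constant exceeds all the energies considered. Besides the composition formula in the classes $S(\kappa)$, we have used the following results.

\medskip\noindent(A1) \emph{Functional calculus and Egorov's theorem} \cite[Chapters 7, 8, 11]{DS}, \cite{Zw}. For $\varphi\in C_c^\infty(\R)$, the operator $\varphi(\hat H)$ is pseudodifferential. Its symbol has a complete expansion with leading term $\varphi(H)$, and is $\bigO(h^\infty)$ off $H^{-1}(\supp\varphi)$. For a smooth step function $\varphi$, the operator $\varphi((\hat H-1)/h^{1/4})$ has symbol $\varphi((H-1)/h^{1/4})+\bigO(h^{1/2})$. For bounded $\theta$, conjugation by $e^{i\theta\hat H/h}$ preserves pseudodifferential operators and transports principal symbols by the flow of $H$. The same holds with $s_j$ in place of $\hat H$.

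\medskip\noindent(A2) \emph{Trace formula} \cite[Chapters 10--12]{DS}. Let $T$ be pseudodifferential with principal symbol $T_0$, and let $I$ be an interval of regular values of $H$. There are smooth functions $c_j$ on $I$, with $c_0(E)=(2\pi)^{-d}\int T_0\,\delta(H-E)\,dx\,dp$, such that $\Tr\varphi(\hat H)T\sim h^{-d}\sum_jh^j\int\varphi c_j$ for $\varphi\in C_c^\infty(I)$. Let $\hat\phi\in C_c^\infty$ equal $1$ near $0$, and suppose that its support contains no nonzero period of an orbit with energy in $I$. Then $\Tr\phi((\hat H-E)/h)T\sim h^{1-d}\sum_jh^jc_j(E)$, locally uniformly for $E\in I$.

\medskip\noindent(A3) \emph{Local Weyl law} \cite{Ho}, \cite[Chapter 4]{Iv}. On a compact set of pairs $(x,E)$ such that $\partial_pH(x,p)\ne0$ whenever $H(x,p)=E$, one has
\[
1_{\{\hat H\le E\}}(x,x)=(2\pi h)^{-d}\,\big|\{p:H(x,p)\le E\}\big|+\bigO(h^{1-d}).
\]

\end{document}
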